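\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\K}{\mathcal K}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}

\begin{document}
\title[Analyticity outside a set of codimension two]{Analyticity of the whole free boundary in the fractional thin obstacle problem outside a set of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $s\in(0,1)$ we prove that the free boundary of the fractional thin obstacle problem with analytic data is a real analytic hypersurface of $\R^n$ outside a closed set of Hausdorff dimension at most $n-2$. The bound is sharp, and no non-degeneracy is assumed. The main step is a unique continuation principle along the free boundary. For $s>1/2$ the linearization at points of even frequency is again an obstacle problem. There our argument rests on positivity instead of smallness.
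\end{abstract}
\maketitle

\section{Introduction}

This article concerns the part of the free boundary in the fractional thin obstacle problem which lies outside the regular set. Let $n\ge2$, $s\in(0,1)$ and $a=1-2s$, and write points of $\R^{n+1}$ as $(x',y)$. Given an obstacle $\phi$ on $B_1'=B_1\cap\{y=0\}$ and an inhomogeneity $f$, we consider local minimizers of $\int_{B_1^+}(\frac12|\nabla\tilde w|^2+\tilde wf)y^a$ under the constraint $\tilde w\ge\phi$ on $B_1'$. They solve
\begin{equation}\label{eq:sig}
\nabla\cdot y^a\nabla\tilde w=y^af\ \text{ in }B_1^+,\qquad \min\Big\{\tilde w-\phi,\,-\lim_{y\to0_+}y^a\p_y\tilde w\Big\}=0\ \text{ on }B_1'.
\end{equation}
The \emph{free boundary} $\Gamma$ is the boundary of the \emph{contact set} $\{\tilde w=\phi\}$ in $B_1'$. Each of its points has a frequency $\la\ge1+s$, and the points with $\la=1+s$ are called \emph{regular}. Koch, R\"uland and Shi \cite{KRS} proved that the regular set is analytic when the data are. However, the regular set may be empty, and the other points may fill a hypersurface: for every $m\ge1$ there are solutions with traces $(x_n)_+^{2m-1+s}$ and $x_n^{2m}$.

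\subsection{Main result}
We show that, up to a set of lower dimension, the free boundary always looks like one of these examples.

\begin{thm}\label{thm:1}
Let $n\geq2$ and $s\in(0,1)$, and let $\tilde w$ solve \eqref{eq:sig} with $\phi$ and $f$ real analytic (up to $B_1'$). Then there is a relatively closed set $\Sigma\subset\Gamma$ with $\dim_{\mathcal H}\Sigma\le n-2$ such that $\Gamma\setminus\Sigma$ is a real analytic hypersurface of $\R^n$. Near each point of $\Gamma\setminus\Sigma$ there are an integer $m\ge1$ and a smooth positive function $c$ such that on $B_1'$
\begin{equation}\label{eq:normal}
\tilde w-\phi=c\,(\mathbf d_+)^{2m-1+s}\qquad\text{or}\qquad\tilde w-\phi=c\,\mathbf d^{2m},
\end{equation}
where $\mathbf d$ is a signed distance to $\Gamma$.
\end{thm}

The bound is attained by the polynomial solution with trace $x_1^2x_2^2$. For $C^\infty$ obstacles the statement is false \cite{FR}. The theorem implies that the free boundary points of frequency $2m+2s$ form a set of dimension at most $n-2$. For $s=1/2$ such points exist \cite{F26}. We make no claim about $\Sigma$ beyond its dimension.

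\subsection{Strategy of the proof}
Outside a set of dimension $n-2$, the solution converges to a planar profile at an algebraic rate. Near such a point we argue as follows.

\emph{Traces.} At each scale we approximate the solution by a solution of a linear problem, and expand the latter in the direction normal to an analytic hypersurface. The coefficients below the expected order, which we call traces, are holomorphic and measure the failure of \eqref{eq:normal}. The hypersurface is updated from scale to scale, in the spirit of Almgren's center manifold. Points at which the traces vanish to finite order form a set of dimension at most $n-2$.

\emph{Unique continuation.} Infinite order of vanishing must be shown to imply \eqref{eq:normal}. At non-integer type frequencies ($2m-1+s$ and $2m+2s$) the traces change between scales by a superlinear power of their size. This suffices, provided they are holomorphic in $\log|x|$ on sectors of opening almost $\pi$. We obtain such sectors from a complex version of the parameter trick of \cite{An,KRS}.

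\emph{Even frequencies.} Here there is no power gain for $s\ge1/2$, and for $s>1/2$ there is no gain at all, because sets of codimension two have positive capacity. We use instead that the error is the potential of a positive measure. As in Pringsheim's theorem on power series with positive coefficients, its singularities cannot cancel.

\subsection{Context and literature}

\subsubsection{Relation to the fractional obstacle problem}
By the extension of \cite{CS}, Theorem \ref{thm:1} contains the following statement.

\begin{thm}\label{thm:2}
Let $u$ solve $\min\{(-\Delta)^su,u-\phi\}=0$ in $\R^n$, with $\phi$ real analytic near $\p\{u=\phi\}$. Then $\p\{u=\phi\}$ is a real analytic hypersurface outside a closed set of dimension at most $n-2$.
\end{thm}

\subsubsection{Literature}
The regular set is $C^{1,\alpha}$ by \cite{CSS}. Its smoothness and analyticity are due to \cite{DS,KPS} for $s=1/2$ and to \cite{JN,KRS} in general. Points of even frequency are covered by countably many $C^1$ manifolds \cite{GP,GR}, and by $C^2$ manifolds outside a set of dimension $n-2$ \cite{FJ}. Focardi and Spadaro \cite{FSp} proved that $\Gamma$ is rectifiable, with locally finite measure.

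The closest earlier work is that of Franceschini and Serra \cite{FSe}. For $s=1/2$ they cover $\Gamma$ by countably many $C^{1,1}$ manifolds outside a set of dimension $n-2$. They ask whether $\Gamma$ is smooth after removing a lower dimensional set, and whether the good points of higher frequency can form Cantor-like sets. Covering results leave both questions open. Theorem \ref{thm:1} answers the first one for all $s$, and it excludes such Cantor sets in dimensions above $n-2$. For two-valued harmonic functions, Krummel \cite{Kr} proved analyticity of the branch set where the frequency is assumed to be constant.

Section \ref{sec:asymp} adapts the counting of scales of \cite{FSe} to all $s$. The limit problem in Section \ref{sec:even} is the very thin obstacle problem of \cite{FJ}. The frequency gap used there is of the type found in \cite{FSa,CC}.

\subsection{Organization of the article}
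Section \ref{sec:pre} fixes the set-up and Section \ref{sec:asymp} gives the leading order asymptotics. Sections \ref{sec:app} and \ref{sec:uc} treat the frequencies $2m-1+s$ and $2m+2s$, and Section \ref{sec:even} treats the even ones. Theorem \ref{thm:1} is proved in Section \ref{sec:proof}. The linear estimates are deferred to the Appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{Set-up and notation}
We put $d=n-1$, $X=(x,t,y)\in\R^d\times\R\times\R$, $z=(t,y)$ and $L_a=\nabla\cdot|y|^a\nabla$. We call $\{y=0\}$ the thin space and $\{z=0\}$ the edge. Functions are even in $y$, and Lebesgue and Sobolev norms in $\R^{n+1}$ carry the weight $|y|^a$.

The Fuchsian Cauchy--Kovalevskaya theorem \cite{BG} locally gives an analytic $P$ with $\nabla\cdot y^a\nabla P=y^af$, and with $P=\phi$, $\p_yP=0$ on the thin space. The even extension $u$ of $\tilde w-P$ satisfies
\begin{equation}\label{eq:u}
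u\ge0\text{ on }\{y=0\},\qquad\mu:=-L_au\ge0,\qquad\operatorname{supp}\mu\subset\{u=0,\ y=0\}.
\end{equation}
From now on $u\not\equiv0$ solves \eqref{eq:u}. The difference $w$ of two solutions satisfies $wL_aw\ge0$.

Up to a positive factor and a reflection, the homogeneous solutions $h=h(z)$ of degree $\la\geq 1+s$ are the following, where $m\ge1$ \cite[Proposition A.1]{FSp}:
\begin{itemize}
\item type I: $\la=2m-1+s$ and $h(t,0)=t_+^\la$;
\item type II: $\la=2m+2s$, $h(t,0)=0$ and $y^a\p_yh\to-ct^{2m}$ as $y\to0_+$;
\item type III: $\la=2m$, $h(t,0)=t^\la$ and $L_ah=0$.
\end{itemize}
We use the following known facts.
\begin{itemize}
\item[(K1)] \cite{CSS,FSp} The functions $u$, $\nabla_{x,t}u$ and $y^a\p_yu$ are locally H\"older continuous in $\{y\ge0\}$, with bounds in terms of $\|u\|_{L^2}$.
\item[(K2)] \cite{CSS,FSp} Almgren's frequency is monotone at contact points, and it is constant only for homogeneous solutions. Blow-ups are homogeneous. A $\la$-homogeneous solution is invariant in the direction of any point of frequency at least $\la$.
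\item[(K3)] \cite[Theorems 1.1, 1.3]{FSp} We have $\dim\Gamma\le n-1$ (also for $n=1$). Outside a set of dimension at most $n-2$, the frequency is of type I, II or III.
\item[(K4)] \cite{GR}, \cite[Proposition 1.10]{FJ} Outside a set of dimension at most $n-2$, each $X_0\in\Gamma$ of type III satisfies $u(X_0+X)=c\,h(QX)+O(|X|^{\la+1})$, with $c>0$ and $Q$ a rotation of the thin space.
\end{itemize}

\subsection{The linear problem}
Let $\xi_1=(|z|+t)/2$ and $\xi_2=(|z|-t)/2$. For the first two types we set
\[
\begin{array}{lllll}
\text{I:}&\Pi=\{y=0,\ t\le0\},&h_0=\xi_1^s,&q=\la-s,&c_\la=\la,\\
\text{II:}&\Pi=\{y=0\},&h_0=-(\xi_1\xi_2)^s,&q=\la-2s,&c_\la=q.
\end{array}
\]
Functions vanishing on $\Pi$ satisfy Hardy's inequality $\|\psi/|z|\|_{L^2}\le C\|\nabla\psi\|_{L^2}$.

Fix $\ep\in(0,\frac1{10})$ and a small $\kappa>0$. For $x\in\C^d$ let
\[
\mathsf N(x)=\inf\{e^{\ep|\theta|}(|x_1|+|x_2|/\kappa):\ x=e^{i\theta}(x_1+ix_2),\ x_1,x_2\in\R^d,\ \theta\in\R\},
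\]
and let $\Omega_r=\{\mathsf N<r\}$. The function $\mathsf N$ is Lipschitz, satisfies $\mathsf N(x)\ge|x|$ with equality on $\R^d$, and
\begin{equation}\label{eq:N}
\mathsf N(e^\zeta x)\le e^{\Ree\zeta+\ep|\Imm\zeta|}\mathsf N(x).
\end{equation}
We call $g$ \emph{admissible} if it is holomorphic in $\Omega_1$, $g(0)=0$, $\nabla g(0)=0$ and $|\nabla^2g|\le\kappa$. Normal coordinates around its graph are given by
\[
\Phi_g(x,t,y)=\big((x,g(x))+tJ^{-1}(-\nabla g,1),\,y\big),\qquad J=(1+\nabla g\cdot\nabla g)^{1/2}.
\]
They transform $L_a$ into $L_g=\nabla\cdot|y|^aA_g\nabla$. Here $A_g=I+O(\kappa)$ is a holomorphic function of $(\nabla g,t\nabla^2g)$, so $L_g$ makes sense for complex $g$. It is block diagonal, with a scalar $z$-block.

A \emph{$g$-solution} in $B_r$ is a function $V\in H^1(B_r)$ with $V=0$ on $\Pi$ and $L_gV=0$ in $B_r\setminus\Pi$. We write $V=h_0v(x,\xi)$. Since $|z|\,|y|^{-a}\nabla_z\cdot|y|^a\nabla_z=\sum_i(\xi_i\p_i^2+(1-s)\p_i)$ and $|z|\p_t=\xi_1\p_1-\xi_2\p_2$, the equation becomes
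\begin{equation}\label{eq:v}
\sum_{i=1}^2(\xi_i\p_i^2+\gamma_i\p_i)v=b(x,t)(\xi_1\p_1-\xi_2\p_2+c)v+(\xi_1+\xi_2)\mathcal Tv.
\end{equation}
Here $\gamma_i\in\{1-s,1+s\}$, the operator $\mathcal T$ is of second order in $x$, and all coefficients are analytic.

\begin{prop}\label{prop:lin}
Let $\kappa=\kappa(\ep)$ be small, $g$ admissible and $V$ a $g$-solution in $B_1$. Then $v$ is smooth in $(x,\xi)$, and the \emph{traces} $b_i(V)=\frac1{i!}\p_{\xi_1}^iv(x,0)$ extend holomorphically to $\Omega_1$. For each $K$ and $0<\eta<\frac1{10}$,
\[
\|V\|_{K,1-\eta}\le C\eta^{-C}\|V\|_{L^2(B_1)},\qquad\text{where }\|V\|_{K,r}:=\|v\|_{C^K(B_r)}+\sum_{i\le K}\sup_{\Omega_r}|b_i|.
\]
The exponent does not depend on $\ep$. If $g$ and the boundary values depend holomorphically on a parameter, then so do $v$ and the traces.
\end{prop}

By \eqref{eq:v} and induction on the power of $\xi_2$, the Taylor coefficients of $v$ in $\xi$ of degree at most $k$ are linear combinations of derivatives of $b_0,\dots,b_k$. For $g=0$, solutions are orthogonal sums of homogeneous ones, with degrees in $\la+\mathbb Z$. We normalize $h=h_0v_h$ by $v_h(\xi_1,0)=\xi_1^q$. Then $v_h(0,\xi_2)=(-1)^qc\,\xi_2^q$ with $c>0$. In type I we have $V=t^sv$ on the thin space for $t>0$, and $y^a\p_yV\to c|t|^{-s}v$ for $t<0$. In type II we have $y^a\p_yV\to-cv$.

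\subsection{Thin scales}
Fix $\theta\le\frac12$, $\varkappa\in(n-2,n)$ and a bounded set $E\subset\R^n$. We call $j$ \emph{thin} at $X\in E$ if $\mathcal H^\varkappa_\infty(E\cap B_{\theta^j}(X))\le(\theta/4)^n\theta^{j\varkappa}$, the content being computed with radii of balls. If a sequence of rescalings of $E$ accumulates only on a closed set of dimension at most $n-2$, then the corresponding scales are eventually thin.

\begin{lem}\label{lem:dim}
The set of $X\in E$ at which the non-thin $j$ have lower density less than $\eta$ has dimension at most $\varkappa+o(1)$ as $\eta\to0$.
\end{lem}

\begin{proof}
For $S\subset\{0,\dots,J-1\}$ let $E_S$ consist of the points whose non-thin indices below $J$ are exactly $S$. Cover $E_S$ by unit balls centered in $E_S$. As long as a ball has radius $\theta^j$ with $j<J$, replace it by smaller balls centered in $E_S$ whose radii are powers of $\theta$. If $j\notin S$, this can be done without increasing $\sum r^\varkappa$. If $j\in S$, it costs a factor $C(n,\theta)$. We end with radii at most $\theta^J$ and $\sum r^\varkappa\le C^{1+|S|}$.

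There are $e^{o(1)J}$ sets $S$ with $|S|\le\eta J$, and each point in question lies in such an $E_S$ for infinitely many $J$. Summing $r^{\varkappa'}$ over all these covers gives a convergent series for $\varkappa'>\varkappa+o(1)$.
\end{proof}

\section{Asymptotics}\label{sec:asymp}

In this section and the next two, $\la$ is of type I or II.

\begin{prop}\label{prop:rate}
Outside a set of dimension at most $n-2$, for each $X_0\in\Gamma$ of frequency $\la$ there are $\alpha,c>0$ and a rotation $Q$ such that
\[
\|r^{-\la}u(X_0+r\,\cdot)-c\,h\circ Q\|_{L^2(B_1)}=O(r^\alpha).
\]
\end{prop}

\begin{lem}\label{lem:linz}
Let $u_k$ solve \eqref{eq:u} in $B_1$, let $h_k=c_kh$ with $c_k\to c>0$, and let $\|u_k-h_k\|_{L^2(B_1)}\le A_k\to0$. Along a subsequence, $w_k=(u_k-h_k)/A_k$ converges in $H^1_{loc}$ to a $0$-solution $w$. Moreover:
\begin{itemize}
\item[(i)] If $0$ has frequency at least $\la$ for all $u_k$, then $w=O(|X|^\la)$.
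\item[(ii)] Any limit of free boundary points of $u_k$ in $B_{1/2}$ of frequency at least $\la$ is a point $(x,0)$ with $b_i(w)(x)=0$ for $i\le q-2$.
\end{itemize}
\end{lem}

\begin{proof}
For each cut-off function $\chi$ we have
\[
\int\chi^2(\tfrac12|y|^a|\nabla w_k|^2+w_kL_aw_k)\le2\int|y|^a|\nabla\chi|^2w_k^2 .
\]
Thus $w_k$ is bounded in $H^1_{loc}$. By (K1), away from the edge the contact set of $u_k$ is eventually $\Pi$. So the limit $w$ is a $0$-solution and the convergence is strong away from the edge. Now let $\chi$ localize to $\{|z|\le\rho\}$. By Hardy's inequality for $w$, the right hand side tends to zero as $k\to\infty$ and then $\rho\to0$. Hence $w_k\to w$ in $H^1_{loc}$ and $w_kL_aw_k\to0$ locally in mass.

Let $\mathcal W_r(v)=\int_{B_r}|y|^a|\nabla v|^2-\frac\la r\int_{\p B_r}|y|^av^2$. In case (i), (K2) gives $\mathcal W_r(u_k)\ge0$. Therefore
\[
\mathcal W_r(u_k-h_k)=\mathcal W_r(u_k)+2\int_{B_r}u_kL_ah_k\ge-2A_k^2\int_{B_r}w_kL_aw_k .
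\]
So $\mathcal W_r(w)\ge0$ for all $r$, which excludes homogeneous components of degree less than $\la$.

In case (ii) the points $X_k=(x_k,t_k,0)$ satisfy $t_k\to0$. Apply (i) at $X_k$ to $(u_k-h_k(\cdot-X_k))/(A_k+|t_k|)$. The limit $c_1w+c_2\p_th$, with $(c_1,c_2)\ne0$, vanishes to order $\la$ at $(x,0)$. Since $\p_th$ has order $\la-1$, we have $c_1\ne0$. Finally, $b_i(\p_th)=0$ for $i\le q-2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rate}]
Let $E$ be the set of free boundary points of frequency $\la$, and let $\theta=\frac14$. For $X\in E$ let $A_j$ be the distance in $L^2(B_1)$ from $u(X+\theta^j\cdot)/\|u(X+\theta^j\cdot)\|$ to the set of all $c\,h\circ Q$.

Given $\varkappa>n-2$ and $\gamma>0$, there is $\epsilon>0$ such that $A_j\le\epsilon$ implies
\begin{equation}\label{eq:dich}
A_{j+1}\le(1+\gamma)A_j,\qquad\text{and either }A_{j+1}\le A_j/2\text{ or $j+1$ is thin at $X$.}
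\end{equation}
Indeed, consider a sequence with $A_j\to0$ and the limit $w$ from Lemma \ref{lem:linz}. By (i) and orthogonality, $\theta^{-\la}\|w(\theta\cdot)\|\le\|w\|\le1$, which gives the first assertion. If some $b_i(w)$ with $i\le q-2$ is not identically zero, its zero set has dimension at most $n-2$, and (ii) gives thinness. Otherwise the $\la$-homogeneous part of $w$ has the form $ch+(e\cdot x)\p_th$. It is absorbed by changing $c$ and $Q$, and we get $A_{j+1}\le(\theta+o(1))A_j$.

If $A_j>\epsilon$ and $j$ is large, then $j+1$ is thin as well. Indeed, along such scales the blow-ups are not planar, and by (K2) the rescalings of $E$ accumulate on a subspace of dimension at most $n-2$.

Suppose the non-thin indices have lower density at least $\eta$ at $X$, and choose $\gamma$ with $(1+\gamma)2^{-\eta}<1$. Then $\min\{A_j,\epsilon\}$ decays geometrically. The best approximations of $\theta^{-j\la}u(X+\theta^j\cdot)$ at consecutive scales have relative distance $O(A_j)$, so they converge geometrically to a nonzero limit. This is the claim at $X$. For the remaining points we use Lemma \ref{lem:dim} and let $\eta\to0$ and $\varkappa\to n-2$.
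\end{proof}

\section{Analytic Approximations}\label{sec:app}

Let $0$ be a point as in Proposition \ref{prop:rate}, normalized so that $u_R:=R^{-\la}u(R\,\cdot)=h+O(R^\alpha)$ in $L^2(B_2)$, with $\alpha\le1$. We fix $K=q+2$. The exponents $\gamma\ll\delta\ll\delta_0$ below depend only on $n,s,\la$, and $\kappa_1\ll\kappa$ is a small constant. Given a small $D>0$ we put $\eta=D^\gamma$, and $\lesssim$ hides a factor $C\eta^{-C}$.

In the next two lemmas $g$ is admissible and real on $\R^d$, $V$ is a $g$-solution in $B_1$, and
\begin{equation}\label{eq:hyp}
\sup_{\Omega_1}|\nabla^2g|+\|V-h\|_{K,1}\le2\kappa_1,\qquad|b_i(V)|\le CD\ \text{ on }\Omega_1\text{ for }i<q.
\end{equation}
The first lemma describes the effect of moving the graph. It is proved in the Appendix.

\begin{lem}\label{lem:var}
Let $\varphi$ be holomorphic in $\Omega_1$ and real on $\R^d$, with $\varphi(0)=0$, $\nabla\varphi(0)=0$ and $|\varphi|\le D$. There is a $(g+\varphi)$-solution $V_1$ in $B_{1-\eta}$ such that
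\begin{gather*}
\|V_1-V\circ\Phi_g^{-1}\circ\Phi_{g+\varphi}\|_{L^2(B_{1-2\eta})}\lesssim D^2,\qquad\|V_1-V\|_{K,1-2\eta}\lesssim\sup|\varphi|,\\
|b_{q-1}(V_1)-b_{q-1}(V)-c_\la J^{-1}\varphi\,b_q(V)|\lesssim D^{3/2}\quad\text{on }\Omega_{1-2\eta}.
\end{gather*}
\end{lem}

The second lemma contains the superlinear gain.

\begin{lem}\label{lem:gain}
Let $\tilde u=u_R\circ\Phi_g$ satisfy $\|\tilde u-V\|_{L^2(B_1)}\le CD$. There are $\alpha_0,\delta_0>0$ with the following properties. In $B_{1-\eta}\cap\{|z|\ge D^{\alpha_0}\}$ the contact set of $\tilde u$ is $\Pi$. Moreover, there is a $g$-solution $V'$ in $B_{1-3\eta}$ with $|\tilde u-V'|\le D^{1+\delta_0}$.
\end{lem}

\begin{proof}
\emph{Step 1: Signs.} By \eqref{eq:v} and Cauchy's estimates, the Taylor coefficients of $v$ of degree less than $q$ are bounded by $\mathcal D=C\eta^{-C}D$. Hence $v=v_h+O(\mathcal D+\kappa_1|z|^q)$. Put $\rho_1=(C\mathcal D)^{1/q}$. On the thin space, $v$ has the sign of $v_h$ and $|v|\ge c|t|^q$ for $|t|\ge\rho_1$, while $|v|\le C\mathcal D$ for $|t|\le\rho_1$.

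Let $w=\tilde u-V$. Interpolation with (K1) gives $|w|+|y^a\p_yw|\lesssim|z|^{-C}D^c$. Put $\rho_0=D^{\alpha_0}$ with $\alpha_0$ small. For $|t|\ge\rho_0$ it follows that $\tilde u>0$ off $\Pi$ and $y^a\p_y\tilde u<0$ on $\Pi$. This is the first assertion.

\emph{Step 2: Decay towards the edge.} Let $b=\frac12\min\{s,1-s\}$. On the thin space $V\ge-C\mathcal D\rho_1^b$, and the positive part of $L_gV$ has density at most $C\mathcal D\rho_1^b|t|^{-s-b}$. The potential of $|t|^{-s-b}$ on the unit ball, with kernel $|X|^{-d-a}$, is bounded. So there is $G$ with $0\le G\le C\mathcal D\rho_1^b$ such that $V+G$ is a supersolution which is non-negative on the thin space.

Then $(w-G)_+$ and $(-w)_+$ are subsolutions. They are bounded by $C\mathcal D$ by local boundedness \cite{FKS}, and they vanish on $\Pi\cap\{|t|\ge\rho_0\}$. This set has positive capacity density at all radii between $C\rho_0$ and $\eta$. By the boundary decay estimate \cite{FJK} there is $\alpha_1>0$ with
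\begin{equation}\label{eq:dec}
|w|\lesssim D\big(\rho_1^b+(|z|+\rho_0)^{\alpha_1}\big)\quad\text{in }B_{1-2\eta}.
\end{equation}

\emph{Step 3: Correction.} Let $w'$ be the $g$-solution in $B_{1-3\eta}$ with boundary values $(1-\chi)w$, where $\chi$ cuts off from $\{|z|\le\rho_0\}$ to $\{|z|\le2\rho_0\}$. Let $k$ be the bound \eqref{eq:dec} for $|z|\le\sqrt{\rho_0}$. On balls of radius $\sqrt{\rho_0}$ centered on the edge, $(|w'|-k)_+$, extended by zero, is a subsolution vanishing on $\Pi$. The decay estimate gives
\[
|w|+|w'|\lesssim D(\rho_1^b+\rho_0^{\alpha_1/2})\quad\text{for }|z|\le2\rho_0 .
\]
Outside this tube $w-w'$ solves the linear problem and vanishes on $\Pi$ and on the sphere. By the maximum principle $V'=V+w'$ has the required property.
\end{proof}

\begin{defi}\label{def:model}
A \emph{$D$-model at scale $R$} consists of an admissible real $g$ and a $g$-solution $V$ in $B_1$ with the following properties. Let $\psi=Jb_{q-1}/(c_\la b_q)$, let $\ell$ be its first order Taylor polynomial at $0$, and let $\beta=(b_0,\dots,b_{q-2},\ell)$. Then
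\begin{gather*}
\sup_{\Omega_1}|\nabla^2g|+\|V-h\|_{K,1}\le\kappa_1,\qquad\|u_R\circ\Phi_g-V\|_{L^2(B_1)}\le D^{1+5\delta},\\
|\beta|\le D\quad\text{and}\quad|\psi-\ell|\le D^{1+2\delta}\quad\text{on }\Omega_1.
\end{gather*}
\end{defi}

\begin{prop}\label{prop:chain}
If $R_0$ is small, there are $D_j$-models $(g_j,V_j)$ at scales $R_j$, $j\ge0$, with
\[
R_{j+1}=(1-10D_j^\gamma)R_j,\qquad D_{j+1}=\max\Big\{\sup_{\Omega_1}|\beta_{j+1}|,\,D_j^{1+\delta}\Big\},\qquad0<D_j\le R_j^{\alpha/2}.
\]
If two consecutive models are both written at scale $R_j$, then with $r=R_{j+1}/R_j$
\begin{equation}\label{eq:inc}
\sup_{\Omega_r}\big(|\beta_{j+1}-\beta_j|+|\nabla^2(g_{j+1}-g_j)|\big)+\|V_{j+1}-V_j\|_{K,r}\le D_j^{1+\delta}.
\end{equation}
\end{prop}

Since $\log(R_j/R_{j+1})\ge D_j^\gamma$, the sum of the $D_j^{1+\delta}$ over a range of scales of bounded ratio is at most $C\sup D_j^{1+\delta/2}$. We use this repeatedly.

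\begin{proof}
We start with $(0,h)$ and $D_0=R_0^{\alpha/2}$. Given a $D$-model, apply Lemma \ref{lem:var} with $\varphi=\ell-\psi$, and then Lemma \ref{lem:gain} to $(g+\varphi,V_1)$ on a slightly smaller ball. The resulting $V'$ is within $D^{1+\delta_0}$ of $u_R\circ\Phi_{g+\varphi}$. Hence $\|V'-V_1\|_K\lesssim D^{1+5\delta}$ by Proposition \ref{prop:lin}. This gives \eqref{eq:inc}, and
\[
\psi'=\psi+\varphi+O(D^{1+4\delta})=\ell+O(D^{1+4\delta}).
\]
The same bound follows for $\psi'-\ell'$. As $D_{j+1}\ge D^{1+\delta}$, the rescaled pair satisfies the last three inequalities in Definition \ref{def:model}.

It remains to propagate the bounds $D_j\le R_j^{\alpha/2}$ and $\sup|\nabla^2g_j|+\|V_j-h\|_{K,1}\le R_j^{\alpha/2}$. Assume them for all earlier indices, and put $\alpha'=\frac\alpha2(1+\frac\delta2)$. By \eqref{eq:inc},
\[
|\nabla^2g_j|\le\sum_{i<j}(R_j/R_{i+1})D_i^{1+\delta}\le CR_j^{\alpha'} .
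\]
The same holds at all earlier indices $i$, so $\|V_i-h\|_{L^2}\le CR_i^{\alpha'}$. Compare $V_i$ with the $g_i$-solution having boundary values $h$, and apply Schwarz's lemma to the family $\sigma g_i$, $\sigma\in\C$. Proposition \ref{prop:lin} gives $\|V_i-h\|_{K,1/2}\le CR_i^{\alpha'}$.

Now add the increments \eqref{eq:inc}, starting from an index with $R_i\approx3R_j$, or from $i=0$ if there is none. We obtain $\|V_j-h\|_{K,1}+\sup|\beta_j|\le CR_j^{\alpha'}$. Since $\alpha'>\alpha/2$, the induction closes.
\end{proof}

There are three possibilities.
\begin{itemize}
\item[(a)] $R_j\to R_\infty>0$.
\item[(b)] $R_j\to0$ and $k:=\liminf\log D_j/\log R_j<\infty$.
\item[(c)] $R_j\to0$ and $D_j=O(R_j^N)$ for all $N$.
\end{itemize}
In case (a), $\sum D_j^\gamma<\infty$. So in the original variables the models converge near $0$ to a pair $(g,V)$ with $g$ analytic, $V=u\circ\Phi_g$, $b_i=0$ for $i<q$, and $b_q>0$. In type I this is the first alternative in \eqref{eq:normal}. In type II it contradicts $0\in\Gamma$.

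\begin{prop}\label{prop:finite}
The points at which {\rm(b)} occurs form a set of dimension at most $n-2$.
\end{prop}

\begin{proof}
\emph{Step 1: The leading polynomial.} Assign to the monomial $x^\nu$ the weight $|\nu|+i-q$ in the component $b_i$, and the weight $|\nu|-1$ in $\ell$. Rescaling by a factor $r$ multiplies terms of weight $l$ by $r^l$. There is a non-integer $k'>k$ such that the increments over each dyadic range of scales near $R$ add up to $O(R^{k'})$.

Split each increment into its Taylor terms of weight below and above $k'$. Sum the former over the scales below $R_j$ and the latter over the scales above $R_j$. Both sums are geometric, and we obtain
\[
\beta_j=\sum_{l<k'}R_j^lP_l+O(R_j^{k'})\quad\text{on }\Omega_1,
\]
with fixed polynomials $P_l$ of weight $l$. They cannot all vanish, for then $D_j=O(R_j^{k'})$. By the recursion for $D_j$, the least $l$ with $P_l\ne0$ equals $k$, and $D_j=O(R_j^k)$. As $k>0$, the $\ell$-component of $P_k$ vanishes. Decreasing $k'$, we may assume $k'<k+1$ and $k'<k(1+5\delta)$.

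\emph{Step 2: Comparison of two points.} By a countable decomposition, it suffices to consider a set $E$ on which $k$, $k'$ and all constants are fixed. Let $X_0\in E$, let $r$ be a small scale of its sequence, and rescale by $r$. Let $X_1\in E\cap B_{1/4}$ and write $X_1=\Phi_g(x_1,t_1,0)$, where $g$ belongs to the model at $X_0$. Take a model at $X_1$ of comparable scale. Both approximate $u$ up to $\epsilon=Cr^{k'}$.

Let $\rho=r^{\gamma'}$ with $\gamma'$ very small. By Lemma \ref{lem:gain}, $|t_1|$ is smaller than a high power of $\rho$. Restrict both models (type I), or their weighted normal derivatives (type II), to the line $t\mapsto\Phi_g(x_1,t,0)$. With $e=c_\la-q$, we get functions $t^ef(t)$ and $(t-t_1)^e\tilde f(t-t_1)$, where $f$ and $\tilde f$ have bounded derivatives of every order. The Taylor coefficients of $f$ are $b_i(x_1)$. By Step 1 at $X_1$, those of $\tilde f$ satisfy $\tilde f_i=O(\epsilon)$ for $i<q$, while $\tilde f_q\approx1$.

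On $[\rho,2\rho]$ the two functions differ by $O(\rho^{-C}\epsilon)$, by interior estimates. Expand to first order in $t_1$ and compare Taylor polynomials of high degree. For $i<q$ this gives
\[
b_i(x_1)=\tilde f_i-(i+1+e)\,t_1\tilde f_{i+1}+O(\rho^{-C}(\epsilon+t_1^2)),
\]
with an exponent $C$ independent of $\gamma'$. The case $i=q-1$ shows $t_1=O(r^k)$. For $i\le q-2$ we then get $b_i(x_1)=o(r^k)$, that is $P_k(x_1)=o(1)$. So the rescalings of $E$ accumulate on the zero set of $P_k$ in the edge. All small scales are thin, and Lemma \ref{lem:dim} applies.
\end{proof}

\section{Unique Continuation}\label{sec:uc}

We first isolate the function theory, which is used again in Section \ref{sec:even}. Let
\[
\mathbb D(\tau)=\{\rho\in\C:|\rho|e^{\ep|\arg\rho|}<e^\tau\}.
\]
This set contains the disc $\{|\rho|<e^{\tau-1}\}$ and all $e^\zeta$ with $\Ree\zeta+\ep|\Imm\zeta|<\tau$.

Consider holomorphic functions $\beta_\tau$ on $\mathbb D(\tau)$, $\tau\le\tau_*$, with values in a Banach space and with $B(\tau):=\sup|\beta_\tau|\le1$. Let $M$ be non-decreasing. We call the family \emph{$M$-coherent} if
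\[
|\beta_{\tau'}-\beta_\tau|\le M(\tau)\ \text{ on }\mathbb D(\tau')\text{ for }\tau'\le\tau,
\]
and each Taylor coefficient of $\beta_\tau$ at $0$ tends to zero as $\tau\to-\infty$.

\begin{lem}\label{lem:coh}
Let $\beta_\tau$ be $M$-coherent.
\begin{itemize}
\item[(i)] For $\tau\le\tau_0$ and integers $k\ge1$,
\[
B(\tau)\le e^{Ck}e^{-k(\tau_0-\tau)}\Big(1+\sum_{j\ge0}M(\tau_0-j)e^{kj}\Big).
\]
\item[(ii)] Suppose that $B(\tau)=O(e^{-N\tau^2})$ for all $N$. Let $w>0$, $A\ge1$, and
\begin{equation}\label{eq:gauss}
M(\tau_0-w\sigma)\le e^{-A\sigma^2}\quad\text{for all }\sigma\ge0.
\end{equation}
Then $B(\tau_0-w\sigma)\le C_\ep e^{-A(\sigma^2-C\ep)}$ for $0\le\sigma\le2$.
\end{itemize}
The constants $C$ are absolute.
\end{lem}

\begin{proof}
(i) We may assume $\tau\le\tau_0-3$. Put $f_0=\beta_{\tau_0}$ and $f_j=\beta_{\tau_0-j}-\beta_{\tau_0-j+1}$, and choose $J$ with $\tau_0-J\in[\tau+3,\tau+4)$. Let $T$ denote the Taylor polynomial of degree $k-1$. Then
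\[
\beta_{\tau_0-J}=\sum_{j\le J}(f_j-Tf_j)-\sum_{j>J}Tf_j .
\]
Cauchy's estimates on the discs of radius $e^{\tau_0-j-1}$ bound each term on $\{|\rho|\le e^\tau\}$ as claimed. Finally $|\beta_\tau-\beta_{\tau_0-J}|\le M(\tau_0-J)$.

(ii) We use the variable $\sigma=(\tau_0-\zeta)/w$. The function $\beta^b:=\beta_{\tau_0-wb}$ is holomorphic on the sector
\[
S_b=\{\Ree\sigma-\ep|\Imm\sigma|>b\},
\]
and on $\p S_b$ we have $\Ree\sigma^2\le(1+\ep)b^2-\frac12(\Imm\sigma)^2$. Put $f_0=\beta^0$, $f_j=\beta^{j\ep}-\beta^{(j-1)\ep}$, $k=(1-2\ep)A$ and $\sigma_1=(J+\frac12)\ep$. Let
\[
I_j=\frac1{2\pi i}\int_{\p S_{j\ep}}\frac{e^{k\sigma^2}f_j(\sigma)}{\sigma-\sigma_1}\,d\sigma .
\]
By \eqref{eq:gauss}, $|I_j|\le C_\ep\exp(A\ep-A\ep(j\ep-1)^2)$.

Write $e^{k\sigma_1^2}\beta^{J\ep}(\sigma_1)$ as the difference of the Cauchy integrals over $\p S_{J\ep}$ and $\p S_{(J+1)\ep}$. In the first insert $\beta^{J\ep}=\sum_{j\le J}f_j$. In the second insert $\beta^{J\ep}=\beta^{J'\ep}-\sum_{J<j\le J'}f_j$. Move each contour to the boundary of the sector on which its integrand lives. The term with $\beta^{J'\ep}$ tends to zero as $J'\to\infty$, by the decay of $B$. Hence
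\[
e^{k\sigma_1^2}|\beta^{J\ep}(\sigma_1)|\le\sum_j|I_j|\le C_\ep e^{A\ep}.
\]
The hypotheses are invariant under translation by elements of $S_0$, so the same bound holds on all of $S_{\sigma_1}$. Choosing $\sigma_1\le\sigma<\sigma_1+\ep$ and using coherence once more proves (ii).
\end{proof}

\begin{lem}\label{lem:iter}
Let $M\geq0$ be non-decreasing, with $M(\tau)\le\exp(-e^{-p_0\tau})$ for $\tau\ll0$ and some $p_0>0$. Suppose there are $\delta_1,C_0>0$ such that
\begin{itemize}
\item[(Q)] if $w\le2/p_0$, $\tau_0\le-C_0$, $A\ge C_0(|\tau_0|+|\log w|)$ and \eqref{eq:gauss} holds, then $M(\tau_0-w)\le e^{-(1+\delta_1)A}$.
\end{itemize}
Then $M(\tau)=0$ for $\tau\ll0$.
\end{lem}

\begin{proof}
Let $H(t,A,p)$ be the statement that $M(\tau)\le\exp(-Ae^{p(t-\tau)})$ for $\tau\le t$. It holds for $t\ll0$, $A=e^{-p_0t}$ and $p=p_0$.

Assume $H(t,A,p)$ and let $\tau\le t-2/p$. As $e^{2(\sigma-1)}\ge\sigma^2$, we may apply (Q) with $w=2/p$, $\tau_0=\tau+w$, and $Ae^{p(t-\tau)}$ in place of $A$. This multiplies the exponent at $\tau$ by $1+\delta_1$. Repeating the argument, we gain the factor $(1+\delta_1)^j$ for $\tau\le t-2j/p$. With $\delta'=\frac12\log(1+\delta_1)$ this yields $H(t-2/p,\,e^2A,\,(1+\delta')p)$.

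In all these steps $A$ grows geometrically, while $|t|+|\log p|$ grows at most linearly. So the side condition in (Q) persists if the initial $t$ is sufficiently negative. Under iteration $t$ converges and $A\to\infty$.
\end{proof}

\begin{prop}\label{prop:flat}
If $\ep$ is small in terms of $\delta$, case {\rm(c)} does not occur.
\end{prop}

\begin{proof}
Assume (c). Let $\hat\beta_j$ be $\beta_j$ written in the original variables. For $R_{j+1}<e^\tau\le R_j$ put
\[
\beta_\tau(\rho)=(\hat\beta_j(\rho x))_{x\in\Omega_1},\qquad M(\tau)=\sup_{i\ge j}D_i^{1+\delta/2}>0 .
\]
By \eqref{eq:N}, \eqref{eq:inc} and (c), this family is $M$-coherent for $\tau\ll0$.

We claim that there is $K_0$ such that, for $\epsilon\le1$ and $\tau\ll0$,
\begin{equation}\label{eq:star}
M(\tau)\le\big(B(\tau+\epsilon)+M(\tau+\epsilon)\big)^{1+\delta/4}\quad\text{if }M(\tau)\le\epsilon^{K_0}.
\end{equation}
Indeed, $D_{j-1}^{1+\delta}\le D_j$, so the smallness of $M(\tau)$ gives $\log R_{j-1}\le\tau+\epsilon$. For $i\ge j$, either $D_i=D_{i-1}^{1+\delta}\le M(\tau+\epsilon)$, or $R_i^qD_i\le B(\log R_i)\le B(\tau+\epsilon)+M(\tau+\epsilon)$. As $R_i^q\ge D_i^{\delta/8}$ by (c), the claim follows.

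Suppose that $M(\tau)\le e^{-k(\tau_0-\tau)}$ for $\tau\le\tau_0$, with $k$ large. By (c) this holds for some such $k$ and $\tau_0$. Apply Lemma \ref{lem:coh}(i) with $k-1$, and then \eqref{eq:star} with $\epsilon=1$. We obtain the same bound with $(k,\tau_0)$ replaced by $(\lceil(1+\delta/8)k\rceil,\tau_0-C)$. By iteration, $M(\tau)+B(\tau)\le\exp(-e^{-p_0\tau})$ for $\tau\ll0$ and some $p_0>0$.

Now assume \eqref{eq:gauss}. Lemma \ref{lem:coh}(ii) and \eqref{eq:star} with $\epsilon=\min\{1,\ep w\}$ give
\[
M(\tau_0-w)\le C_\ep\exp\big(-(1+\delta/4)(1-C\ep)A\big).
\]
So (Q) holds with $\delta_1=\delta/8$. Lemma \ref{lem:iter} contradicts $M>0$.
\end{proof}

\section{Even Frequencies}\label{sec:even}

Let $\la$ be of type III. Let $\K(X)=c|X|^{-d-a}$ be the fundamental solution of $L_a$ with pole on the thin space. Even solutions of $L_aU=0$ in $B_r$ are analytic. Their restrictions to the thin space extend to a complex ball of radius $cr$, with the corresponding bounds.

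Let $\mathfrak f(r)$ be the average of $|r\omega-e_1|^{-d-a}$ over $\omega\in S^{d-1}$. For $r<1$, Pizzetti's formula gives
\begin{equation}\label{eq:f}
\mathfrak f(r)={}_2F_1\big(\tfrac{d+a}2,1+\tfrac a2;\tfrac d2;r^2\big)=\sum_{l\text{ even}}c_lr^l,\qquad c_l\approx(1+l)^a .
\end{equation}
In particular $c_l>0$. The analytic continuation satisfies $\mathfrak f(e^\zeta)=c(-\zeta)^{-1-a}(1+o(1))$ with $c>0$, as $\zeta\to0$ with $|\arg(-\zeta)|\le\frac{3\pi}4$.

\subsection{Points of finite order}
Let $E$ be a set of points satisfying (K4) with uniform constants and with $Q$ close to the identity. After rotations, countably many such sets cover all points in (K4). For $X\in E$ we have $\mu(B_r(X))\le Cr^{d+a+\la+1}$.

Let $F$ be the restriction of $u-\K*(\mu|_{B_r(X)})$ to the thin space. On a complex ball of radius $cr$ it differs from the blow-up by $O(r^{\la+1})$. So $\p_t^{\la-1}F=0$ defines a holomorphic graph $t=g(x)$. We put $\beta_i=\p_t^iF(x,g(x))$ for $i\le\la-2$, and
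\[
e(X,r)=r^{-d-a}\mu(B_r(X))+\sum_ir^i\sup|\beta_i|\le Cr^{\la+1},
\]
where the supremum is over the complex ball of radius $cr$ around the $x$-component of $X$.

If $(X,r)$ is replaced by a smaller ball of comparable size, $F$ changes by the potential of the mass in between. To first order $\beta_i$ changes by $\p_t^i$ of this potential. In particular $e(X',r')\le C(r/r')^Ce(X,r)$ whenever the real and the complex balls are nested.

We call $X$ \emph{flat} if $e(X,r)=O(r^N)$ for all $N$.

\begin{prop}\label{prop:evenfinite}
The non-flat points of $E$ form a set of dimension at most $n-2$.
\end{prop}

\begin{proof}
\emph{Step 1: Limits.} Let $X_k\in E$ and $r_k\to0$. Rescale by $r_k$ and divide by $e_k=e(X_k,r_k)>0$. Along a subsequence the measures converge to a measure $\mu_\infty$ on a $d$-plane, which we identify with $\R^d$. The traces converge to holomorphic functions. The same holds at every radius $R$ for which $e(X_k,Rr_k)/e_k$ stays bounded.

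On $\operatorname{supp}\mu$ we have $u=0$, and Taylor's formula in $t$ gives $F\ge\beta_0-o(e_k)$. By lower semicontinuity, $\beta_0+\K*\mu_\infty\le0$ on $\operatorname{supp}\mu_\infty$ near $0$. If $a\ge0$, the kernel is not integrable on $\R^d$, and this forces $\mu_\infty=0$ near $0$.

If $a<0$, the inequality $u\ge0$ on the graph of $g$ passes to the limit in $L^1$. So $\beta_0+\K*\mu_\infty$ is non-negative and vanishes on $\operatorname{supp}\mu_\infty$. It is continuous by the continuity principle for Riesz potentials. Extend $\beta_0$ by the Cauchy--Kovalevskaya theorem and the potential by the kernel $(|x|^2+y^2)^{-(d+a)/2}$. This gives a solution $W$ of \eqref{eq:u} in $\R^{d+1}$, with $s$ replaced by $s-\frac12$, whose measure is a multiple of $\mu_\infty$. It does not depend on the radius $R$ used to define it, and on $B_{cR}$ it is bounded by a constant times the limit of $e(X_k,Rr_k)/e_k$.

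\emph{Step 2: A frequency gap.} Let $a<0$. If $\la'>\la$ is close to $\la$, there is no nonzero $\la'$-homogeneous $W$. Indeed, average $W$ over rotations of $\R^d$. Its trace becomes $c_1|x|^{\la'}$ and its measure $c_2|x|^{\la'+a}dx$, with $c_1,c_2\ge0$. The averaged function is the potential of this measure, with the Taylor polynomial $T_\la$ of degree $\la$ removed from the kernel. This is because the difference is an entire homogeneous solution of non-integer degree. Hence
\[
c_1=c\,c_2\int_0^\infty(\mathfrak f-T_\la\mathfrak f)(r)\,r^{-\la'-1}dr,\qquad c>0 .
\]
As $c_\la>0$ in \eqref{eq:f}, the integral tends to $-\infty$ when $\la'\downarrow\la$. So $c_2=0$, and then $W=0$. We fix such a $\la'\in(\la,\la+1)$, which is arbitrary if $a\ge0$.

\emph{Step 3: Uniform decay.} We claim that
\begin{equation}\label{eq:nogrowth}
e(X,\rho)\le C(\rho/r)^{\la'}e(X,r)\quad\text{for }X\in E,\ \rho\le r\le r_0 .
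\end{equation}
Otherwise take a sequence of counterexamples, and radii $\rho_k\le r_k$ at which $\rho^{-\la'}e(X_k,\rho)$ attains half of its supremum. Then $r_k/\rho_k\to\infty$, and $e(X_k,R\rho_k)\le2R^{\la'}e(X_k,\rho_k)$ for all $R\le r_k/\rho_k$.

Apply Step 1 at the scales $\rho_k$. If $a<0$, then $W$ is global and $|W|\le C|X|^{\la'}$. It is homogeneous by (K2), so it vanishes by Step 2. In all cases $\mu_\infty=0$. The limiting traces are then entire and bounded by $C|x|^{\la'-i}$, so they vanish too. This contradicts the normalization.

\emph{Step 4: Thinness.} Fix a small $\theta$ and a large $\Lambda$. If $j$ is large and $e(X,\theta^{j+1})\ge e(X,\theta^j)/\Lambda>0$, then $j+1$ is thin at $X$. To see this, apply Step 1 along such scales, and use \eqref{eq:nogrowth} at the other points of $E$.

If $\mu_\infty$ vanishes on the ball where $W$ is defined, or if $a\ge0$, then the limiting traces are not all zero. By \eqref{eq:nogrowth} they vanish at the limit points of $E$. Otherwise $W\not\equiv0$, and $W$ vanishes to order $\la'$ at these points. So they lie either on the free boundary of $W$, or in the interior of its contact set at zeros of the density of $\mu_\infty$. This density is analytic there, and by unique continuation it does not vanish on an open set. Together with (K3), we get a set of dimension at most $d-1$ in each case.

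If $X$ is not flat, then $e(X,\theta^J)\ge\theta^{NJ}$ for some $N$ and infinitely many $J$. Since $e(X,\theta^{j+1})\le Ce(X,\theta^j)$, the indices with $e(X,\theta^{j+1})<e(X,\theta^j)/\Lambda$ have lower density at most $C_N/\log\Lambda$. Let $\Lambda\to\infty$ and apply Lemma \ref{lem:dim}.
\end{proof}

\subsection{Flat points}
Let $0$ be flat, normalized so that $u=h+O(|X|^{\la+1})$. Then $\mu(B_r)=O(r^N)$ for all $N$. So the Taylor series of $F$ converge as $r\to0$ to a formal series $\hat u$, the asymptotic expansion of $u$ on the thin space. As the Taylor coefficients of all $\beta_i$ tend to zero,
\begin{equation}\label{eq:formal}
\hat u=(1+\dots)(t-\hat g(x))^\la
\end{equation}
for a formal series $\hat g$ without constant and linear terms.

\begin{prop}\label{prop:evenflat}
At a flat point, $\mu$ vanishes in a neighborhood.
\end{prop}

\begin{proof}
Adding a dummy variable, we may assume $d\ge2$. Let $\nu=|Y|^{-d-a-\la-1}\mu$, restricted to a small ball, and $m(\tau)=\nu(B_{e^\tau})$. Suppose $m>0$ everywhere.

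\emph{Step 1: A coherent family.} Let $\mathsf L$ be the Lie norm on $\C^n$ \cite{Si}. It is a complex norm, it is Euclidean on $\R^n$, and $(X-Y)\cdot(X-Y)\ne0$ for real $Y$ with $|Y|>\mathsf L(X)$. Factoring the quadratic polynomial $\rho\mapsto(\rho X-Y)\cdot(\rho X-Y)$ gives $|(X-Y)\cdot(X-Y)|\ge(|Y|-\mathsf L(X))^2$. Let $\tilde\K(X,Y)$ be $\K(X-Y)$ minus its Taylor polynomial of degree $\la$ in $X$. Then
\begin{equation}\label{eq:ker}
|\tilde\K(X,Y)|\le C\big(1-\mathsf L(X)/|Y|\big)^{-d-a}\,\mathsf L(X)^{\la+1}|Y|^{-d-a-\la-1}.
\end{equation}

Put $K'=d+\la+3$, $K=K'/\ep$, and
\[
\eta(\tau)=\sup_{t\ge0}\big(m(\tau+t)^{1/K}-t\big),\qquad M=\eta^{K-K'} .
\]
These functions are non-decreasing and $O(e^{N\tau})$ for all $N$. Moreover $m\le M$, and
\begin{equation}\label{eq:mM}
M(\tau)\le m(\tau+t)^{1-\ep}\quad\text{if }\eta(\tau+t)\le t .
\end{equation}
On the thin space let $F_\tau=u-\int_{\log|Y|<\tau+\eta(\tau)}\tilde\K(\cdot,Y)\,d\mu(Y)$. We use polar coordinates
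\[
X=e^\zeta(\omega\cos\alpha,\sin\alpha),\quad\omega\cdot\omega=1,\qquad G_\tau=e^{-\la\zeta}F_\tau(X).
\]
For $\omega$ near the real sphere and small $\alpha$ we have $\log\mathsf L(X)\le\Ree\zeta+C(|\Imm\omega|+|\Imm\alpha|)$.

Note that $m(\tau+t)\le(2t)^K$ for $t\ge\eta(\tau)$. By \eqref{eq:ker}, on $\{\log\mathsf L\le\tau\}$ the function $G_\tau-\sin^\la\alpha$ is $O(e^{\Ree\zeta})$ in $C^{\la+2}$. For $\tau'\le\tau\ll0$, the difference $G_{\tau'}-G_\tau$ is $O(e^\tau M(\tau))$ in $C^{\la+2}$ on $\{\log\mathsf L\le\tau'\}$.

By the contraction principle, $\p_\alpha^{\la-1}G_\tau=0$ has a solution $\alpha_\tau(\zeta,\omega)=O(e^{\Ree\zeta})$. It is real for real arguments and has Lipschitz constant $Ce^\tau$. Thus $|\Imm\alpha_\tau|\le Ce^\tau(|\Imm\zeta|+|\Imm\omega|)$, and $\alpha_\tau$ is defined and holomorphic for
\[
\Ree\zeta+\ep|\Imm\zeta|+C|\Imm\omega|<\tau .
\]
For real $\omega$ it is also defined on the disc $|e^\zeta|\le e^\tau(1-e^{\tau/2})$.

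Let $\beta_\tau=(\p_\alpha^iG_\tau|_{\alpha=\alpha_\tau})_{i\le\la-2}$, regarded as a function of $\rho=e^\zeta$ with values in the continuous functions of $\omega\in S^{d-1}$. By \eqref{eq:formal} this family is $M$-coherent. Let $\bar\beta_\tau$ be the spherical average of its component $i=0$. For $\tau'<\tau$, Taylor's formula gives
\begin{equation}\label{eq:linear}
\bar\beta_{\tau'}-\bar\beta_\tau=\int_{\mathrm{shell}}\varphi_Y\,d\mu(Y)+O\big(\Delta(|\beta_\tau|+\Delta)\big).
\end{equation}
Here the shell is $\tau'+\eta(\tau')\le\log|Y|<\tau+\eta(\tau)$, and $\Delta$ is the $C^\la$ norm of $G_{\tau'}-G_\tau$ in $\alpha$. The function $\varphi_Y(\zeta)$ is the spherical average of $e^{-\la\zeta}\tilde\K(X,Y)$ at $\alpha=\alpha_\tau$. Since $u(Y)=0$, the angle $\alpha_Y$ of any $Y\in\operatorname{supp}\mu$ is $O(|Y|^{1/\la})$.

\emph{Step 2: First decay.} Let $k\le e^{-c\tau_0}$ be even and positive, with $c=c(n,s,\la)$ small. Put $\tau_{j+1}=\tau_j-e^{\tau_j}$. We compute the coefficient of $\rho^k$ in \eqref{eq:linear}, for $\tau=\tau_j$ and $\tau'=\tau_{j+1}$, on the circle $|\rho|=(1-1/k)e^{\tau_{j+1}}$. There $\Delta\le Ck^Ce^{\tau_j}\nu(\mathrm{shell})$ and $|\beta_\tau|\le Ce^{\tau_j}$. Replacing $\alpha_\tau$ and $\alpha_Y$ by $0$ causes a relative error $Ck^Ce^{\tau_j/\la}$. By \eqref{eq:f}, the coefficient equals
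\[
c\int_{\mathrm{shell}}|Y|^{1-k}\big(c_{k+\la}+O(k^Ce^{\tau_j/\la})\big)\,d\nu(Y),
\]
and the integrand is positive.

These increments add up to minus the coefficient of $\bar\beta_{\tau_0}$, which is $O(e^{-k\tau_0})$. Hence
\[
\int_{\log|Y|<\tau_0}|Y|^{1-k}d\nu\le Cke^{-k\tau_0}.
\]
Taking $k\approx e^{-c\tau_0}$ and using \eqref{eq:mM}, we obtain $M(\tau)\le\exp(-e^{-p_0\tau})$ for $\tau\ll0$, with $p_0$ independent of $\ep$. Lemma \ref{lem:coh}(i), with $\tau_0=\tau+C$ and $k\approx e^{-p_0\tau/2}$, shows that $B(\tau)=O(e^{-N\tau^2})$ for all $N$.

\emph{Step 3: Verification of {\rm(Q)}.} Assume the hypotheses of (Q), with $C_0$ large. Then fixed powers of $A$, $1/w$ and $e^{-\tau_0}$ are at most $e^{\ep A}$. We use the variable $\sigma=(\tau_0-\zeta)/w$ and the sectors $S_b$ from Lemma \ref{lem:coh}, and we put $\sigma_Y=(\tau_0-\log|Y|)/w$. Define
\[
\Psi(\sigma)=A\big(\sigma^2-\tfrac12(\sigma-1)^2\big),\qquad T(f)=\frac1{2\pi i}\int_{\p S_b}e^{\Psi}f\,d\sigma,
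\]
with the contour oriented upwards. The value $T(f)$ does not depend on $b$ as long as $f$ is bounded and holomorphic. On $\p S_b$, $0\leq b\le2$, we have $\Ree\Psi\le\Psi(b)+C\ep^2A-\frac A4(\Imm\sigma)^2$.

Apply $T$ to \eqref{eq:linear} with $\tau=\tau_0-\frac9{10}w$ and $\tau'=\tau_0-\frac{11}{10}w$. There are three negligible contributions.
\begin{itemize}
\item By Lemma \ref{lem:coh}(ii), $T(\bar\beta_\tau)$ and $T(\bar\beta_{\tau'})$ are $O(e^{-A/200+C\ep A})$.
\item The error term contributes $O(e^{(1.21-1.62+C\ep)A})$.
\item The points $Y$ with $|\sigma_Y-1|\ge\frac1{20}$ contribute $O(e^{-A/800+C\ep A})$. For this take $b=\max\{\sigma_Y,\frac9{10}\}+\frac1A$, and use \eqref{eq:ker} together with $m(\tau_0-w\sigma)\le e^{-A\sigma^2}$.
\end{itemize}
In Step 4 we show that for the remaining $Y\in\operatorname{supp}\mu$
\begin{equation}\label{eq:pos}
\Ree T(\varphi_Y)\ge c\,|Y|^{-d-a-\la}w^{-1-a}A^ae^{\Psi(\sigma_Y)} .
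\end{equation}
It follows that $\int_{|\sigma_Y-1|<1/20}e^{\Psi(\sigma_Y)}d\nu\le e^{-A/1000}$ if $\ep$ is small. Together with the bound for $m$ at $\sigma=1+\frac1{20}$, this gives $m(\tau_0-w+t_0w)\le e^{-(1+t_0)A}$ for a small absolute constant $t_0>0$. By \eqref{eq:mM}, (Q) holds. Lemma \ref{lem:iter} then contradicts $m>0$.

\emph{Step 4: Proof of \eqref{eq:pos}.} Write $Y=|Y|(\omega_Y\cos\alpha_Y,\sin\alpha_Y)$. We have $u(Y)=0$ and $\K\ge0$, so only the Taylor polynomial in $\tilde\K$ can make $F_\tau(Y)$ positive. Hence $G_\tau\le e^{-A/2}$ at $Y$. On the other hand $G_\tau\ge c|\alpha-\alpha_\tau|^\la-CB(\tau)$ for small real $\alpha$. Therefore
\[
|\alpha_Y-\alpha_\tau(\log|Y|,\omega_Y)|\le Ce^{-A/(2\la)}\le e^{\tau_0}w/A .
\]

Let $\zeta'=\zeta-\log|Y|=-w(\sigma-\sigma_Y)$. Consider the region
\[
w/(2A)\le|\zeta'|\le\theta'w,\qquad|\arg(-\zeta')|\le\tfrac{3\pi}4,
\]
where $\theta'=\theta'(p_0)$ is small. Use geodesic polar coordinates on $S^{d-1}$ around $\omega_Y$, with radial variable $\vartheta$. For $|\Imm\vartheta|\le4\theta'w$ the function $\alpha_\tau$ is defined, and its Lipschitz bound gives
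\begin{equation}\label{eq:quad}
(X-Y)\cdot(X-Y)=2e^\zeta|Y|\Big(\cosh\zeta'-\cos\vartheta+O\big(e^{\tau_0/\la}(|\zeta'|^2+|\vartheta|^2)\big)\Big).
\end{equation}

For $\Imm(-\zeta')\ge0$, deform the path $\vartheta\in[0,\pi]$ as follows. It runs along the ray of argument $3\pi/8$ up to modulus $4\theta'w$, returns to the real axis along a circular arc, and then continues to $\pi$. For $\Imm(-\zeta')\le0$ use the conjugate path. For real $\zeta'<0$ no singularity is crossed. On the new path $|\cosh\zeta'-\cos\vartheta|\ge c(|\zeta'|^2+|\vartheta|^2)$ throughout the respective half of the region. Thus $\varphi_Y$ continues holomorphically to the region.

Compare with the same integral without the error term in \eqref{eq:quad}, and note that $\int(|\zeta'|^2+|\vartheta|^2)^{-(d+a)/2}|\vartheta|^{d-2}|d\vartheta|\le C|\zeta'|^{-1-a}$. We get
\[
\varphi_Y=c|Y|^{-d-a-\la}\Big(e^{-\la\zeta'}\mathfrak f(e^{\zeta'})+O(e^{\tau_0/\la}|\zeta'|^{-1-a})+O(1)\Big),
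\]
where $O(1)$ accounts for the Taylor polynomial.

In $T(\varphi_Y)$ take $b=\sigma_Y+1/A$. Replace the part of the contour near its vertex by the wedge $\sigma=b+re^{\pm3\pi i/4}$, $0\le r\le\theta'/2$, joined horizontally to $\p S_b$. If $\ep\ll\theta'$, then off the wedge $\Ree\Psi\le\Psi(\sigma_Y)-cA-cA(\Imm\sigma)^2$, so this part is negligible. On the wedge $\Ree\Psi\le\Psi(\sigma_Y)+C-cAr$. Rescale by $\Psi'(\sigma_Y)\approx2A$ and use the asymptotics of $\mathfrak f$. Dominated convergence and Hankel's formula give
\[
T(\varphi_Y)=c\,|Y|^{-d-a-\la}w^{-1-a}\Psi'(\sigma_Y)^ae^{\Psi(\sigma_Y)}\Big(\frac1{\Gamma(1+a)}+o(1)\Big)
\]
as $C_0\to\infty$. Since $1+a>0$, this proves \eqref{eq:pos}.
\end{proof}

\section{Proof of the Main Result}\label{sec:proof}

Let $\Sigma$ be the set of free boundary points which have no neighborhood in which $\Gamma$ is an analytic hypersurface and \eqref{eq:normal} holds. It is relatively closed. By (K3), (K4) and Proposition \ref{prop:rate}, outside a set of dimension at most $n-2$ the solution converges to a planar profile at an algebraic rate.

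For types I and II, Propositions \ref{prop:finite} and \ref{prop:flat} show that case (a) occurs outside a further set of dimension at most $n-2$. As noted in Section \ref{sec:app}, such points are of type I and do not belong to $\Sigma$.

For type III, Propositions \ref{prop:evenfinite} and \ref{prop:evenflat} show that, outside such a set, $\mu=0$ near the point. Then $u$ is analytic, and its restriction to the thin space has the Taylor series \eqref{eq:formal}. The series $\hat g$ converges, because it solves $\p_t^{\la-1}u=0$. This is the second alternative in \eqref{eq:normal}.

There are only countably many types of $\la$, so $\dim\Sigma\le n-2$. This proves Theorem \ref{thm:1}, and hence Theorem \ref{thm:2}. \qed

\section{Appendix}

\subsection{Proof of Proposition \ref{prop:lin}}
\emph{Step 1: Complex contours.} Let $e^{i\theta}(x_1+ix_2)\in\Omega_{1-\eta}$, where $|\theta|\le\frac\pi2$ and $e^{\ep|\theta|}(|x_1|+|x_2|/\kappa)<1-\eta$. Put
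\[
r_1=1-\tfrac\eta4,\quad r_2=e^{-\ep|\theta|}(1-\tfrac\eta2),\quad r_3=r_2-|x_1|-\tfrac\eta8,\quad l=\log\tfrac{r_1}{r_2}.
\]
Then $l\ge\ep|\theta|+\frac\eta4$ and $r_3\ge|x_2|/\kappa+\frac\eta8$. On $B_{r_1}$ define
\begin{gather*}
\chi_1=\min\{1,l^{-1}\log(r_1/|X|)\},\qquad\chi_2=\min\{r_3,r_3+\tfrac\eta8-|X-(x_1,0)|\}_+,\\
Z(X)=e^{\sigma\chi_1(X)}\big(X+\chi_2(X)(p,0)\big).
\end{gather*}
The parameters $(\sigma,p)\in\C\times\C^d$ range over the $c\eta$-neighborhood of $[0,i\theta]\times[0,ix_2/r_3]$. The $x$-component of $Z$ then stays in $\Omega_{1-\eta/8}$. Pull back the bilinear form of $L_g$ by $Z$. The resulting form depends holomorphically on $(\sigma,p)$.

First let $g=0$ and $p=0$. Put $\tau=\log|X|$, $T=\tau+\sigma\chi_1$ and $c_0=(n-1+a)/2>0$. Evaluate the form on $e^{-c_0T}Y$ and $e^{-c_0T}\bar Y$, with $Y=0$ on $\Pi\cup\p B_{r_1}$. The mixed terms form a total derivative, and we obtain
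\[
\int\Big(\frac{|Y_\tau|^2}{T'}+T'\big(c_0^2|Y|^2+|\nabla_{S^n}Y|^2\big)\Big),
\]
integrated over the cylinder with the spherical weight. As $\Ree T'\ge\frac12$ and $|T'|\le C/\ep$, the real part is coercive, with a constant depending only on $\ep$, $n$ and $s$. General $g$ and $p$ perturbs the form by $C(\ep)\kappa$.

So for small $\kappa$ the pulled back problem, with boundary values $V$, has a unique solution $V^{\sigma,p}$. It is holomorphic in the parameters, and $\|V^{\sigma,p}\|_{H^1}\le C\eta^{-1}\|V\|_{L^2(B_1)}$. For real parameters $Z$ is bi-Lipschitz and preserves $\Pi$, so $V^{\sigma,p}=V\circ Z$.

On $B'=B_{\eta/8}(x_1,0)$ we have $Z=e^\sigma(X+(r_3p,0))$. There $\nabla_xV^{\sigma,p}=r_3^{-1}\nabla_pV^{\sigma,p}$, first for real and hence for all parameters. Cauchy's estimates bound all $x$-derivatives of $V^{\sigma,p}$ in $H^1(B')$ by negative powers of $\eta$. Moreover, $V^{\sigma,p}$ solves in $B'$ the equation associated with $e^{-\sigma}g(e^\sigma(x+r_3p))$, which is again of the form \eqref{eq:v}.

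\emph{Step 2: Regularity in $\xi$.} The Laguerre operator
\[
\mathcal L=\sum_i\big(\xi_i\p_i^2+(\gamma_i-\xi_i)\p_i\big)
\]
has polynomial eigenfunctions, and differentiation maps them to those with shifted parameters. Hence the domain $H^k$ of $(1-\mathcal L)^{k/2}$ consists of the $v$ with
\[
\p^\nu v\in L^2\big(\xi_1^{\gamma_1+\nu_1-1}\xi_2^{\gamma_2+\nu_2-1}e^{-\xi_1-\xi_2}d\xi\big)\quad\text{for }|\nu|\le k .
\]
On compactly supported functions, $\xi_i\p_i$ maps $H^{k+1}$ to $H^k$.

By Hardy's inequality, cut-offs of $v=V^{\sigma,p}/h_0$ and of all its $x$-derivatives lie in $H^1$. They solve \eqref{eq:v} weakly, up to commutators of the same form as its right hand side. So each use of \eqref{eq:v} gains one order, at the cost of a power of $\eta^{-1}$. Since $\bigcap_kH^k\subset C^\infty$ up to the boundary, we obtain the $C^K$ bounds. With $\theta=0$, $x_2=0$, and $B'$ centered at an arbitrary point, this is the real estimate.

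\emph{Step 3: Traces.} The traces of $V^{\sigma,p}$ at $x_1$ are holomorphic in $(\sigma,p)$. For real parameters they equal $e^{\sigma(i+\la-q)}b_i(e^\sigma(x_1+r_3p))$, where $i$ is the index of the trace. This continues $b_i$ to the given point, with the stated bound. The construction applies along the whole segment from $0$ to that point. As $\Omega_1$ is star-shaped, the monodromy theorem shows that the extension is single valued. Additional holomorphic parameters are carried along. \qed

\subsection{Proof of Lemma \ref{lem:var}}
Write $|\varphi|$ for $\sup|\varphi|$. Let
\[
\mathbf v=D\Phi_g^{-1}\,\p_\sigma\Phi_{g+\sigma\varphi}|_{\sigma=0}=(\mathbf v',\varphi/J,0).
\]
Put $\psi_0=\varphi b_0/J$ and
\[
W_1=\mathbf v\cdot\nabla V-\psi_0\,\p_th_0 .
\]
The subtraction removes the only term that is not in $H^1$; in type II we have $\p_th_0=0$. So $W_1$ vanishes on $\Pi$, and $\|W_1\|_{H^1(B_{1-\eta})}\lesssim|\varphi|$.

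Let $V_\sigma$ be the $(g+\sigma\varphi)$-solution in $B_{1-\eta}$ with boundary values $V+\sigma W_1$. It is holomorphic and bounded for $|\sigma|\le c\eta^C/|\varphi|$. With $W=\p_\sigma V_\sigma|_{\sigma=0}$, Cauchy's estimates and Proposition \ref{prop:lin} give
\[
\|W\|_K\lesssim|\varphi|,\qquad\|V_1-V-W\|_K\lesssim|\varphi|^2\quad\text{on the ball of radius }1-2\eta .
\]

Differentiating the equation shows that $L_g(W-\mathbf v\cdot\nabla V)=0$ off $\Pi$. Hence $W_2=W-W_1$ vanishes on $\Pi\cup\p B_{1-\eta}$ and satisfies
\[
L_gW_2=L_g(\psi_0\p_th_0)=|y|^a(f_1\p_t^2h_0+f_0\p_th_0).
\]
The functions $f_0,f_1$ of $(x,t)$ are holomorphic and $\lesssim D|\varphi|$, because $|b_0|\le CD$. On each of the contours above, the right hand side is therefore $\lesssim D|\varphi||y|^a|z|^{s-2}$. By Hardy's inequality its $H^{-1}$ norm is $\lesssim D|\varphi|$.

Step 1 of the previous proof now bounds the continuation of $W_2$ in $H^1$, together with its $x$-derivatives on $B'$, by $\lesssim D|\varphi|$. On $\{\xi_2=0\}$ the continuation of $W_2/h_0=(W-W_1)/h_0$ is smooth in $\xi_1$, with derivatives $\lesssim|\varphi|$. In type I, the trace theorem and interpolation give $|b_{q-1}(W_2)|\lesssim D^{1/2}|\varphi|$. In type II we have $W_2=0$. On the other hand, directly from the definition,
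\[
b_{q-1}(W_1)=c_\la J^{-1}\varphi\,b_q+O(\eta^{-C}D|\varphi|).
\]
This proves the last two estimates of the lemma.

Finally, $\Phi_g^{-1}\circ\Phi_{g+\varphi}=\mathrm{id}+\mathbf v+O(\eta^{-C}|\varphi|^2)$, and this map preserves $y$. Split $V=b_0h_0+(V-b_0h_0)$. The first term has $H^1$ norm $\lesssim D$. The second has its second derivatives in $(x,t)$ in $L^2$. So $V\circ\Phi_g^{-1}\circ\Phi_{g+\varphi}-V-W_1$ is $\lesssim D^2$ in $L^2$. Together with the bound for $W_2$, this gives the first estimate. \qed

\end{document}
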